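\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\DeclareMathOperator{\spn}{Span}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}

\newtheorem{thm}{Theorem}
\newtheorem*{thms}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Mordell-Weil for Cubic Surfaces with a Line]{The Mordell-Weil Problem for\\ Cubic Surfaces with a Rational Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth cubic surface over a number field $K$. The Mordell-Weil problem of Segre and Manin asks whether finitely many points generate $S(K)$ under secant and tangent constructions. Siksek showed that they do when $S$ contains two skew $K$-lines, a hypothesis that makes $S$ rational over $K$. We prove that one $K$-line is enough, and that tangents are not needed. We also show that on such a surface only finitely many Zariski dense sets of $K$-points are closed under secant and tangent constructions. The results are unconditional.

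The proof attaches to the secant process a subgroup of $\PGL_2(F)$, for suitable cubic extensions $F/K$, and shows that it contains a congruence subgroup.
\end{abstract}
\maketitle

\section{Introduction}

On a smooth plane cubic over a number field, finitely many rational points suffice to produce all the others by drawing lines. This is the Mordell-Weil Theorem. Our aim is to prove the same statement for cubic surfaces that contain a rational line.

Let $S\subset\PP^3$ be a smooth cubic surface over a field $K$. If $P$, $Q\in S(K)$ are distinct and the line joining them is not contained in $S$, we write $P\circ Q$ for its third point of intersection with $S$. A subset of $S(K)$ is {\em closed} if it is stable under this operation, and $\Sec(B)$ denotes the smallest closed set containing $B$. If we may also pass from $P$ to the third point on any $K$-line that is tangent to $S$ at $P$ and not contained in $S$, then $B$ generates a set $\spn(B)\supseteq\Sec(B)$. Following \cite{Si}, let $r(S,K)$ be the least size of a set $B$ with $\spn(B)=S(K)$.

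The question whether $S(K)$ is finitely generated goes back to Segre \cite{Seg} and Manin \cite{Ma1,Ma2}. In \cite{Ma3} the version with tangents is called the weak Mordell-Weil problem, and the version without them the strong one. There is numerical evidence in \cite{Ma2,Vi}. There are also finiteness theorems for modified composition laws on $K$-rational surfaces \cite{Ma2,KM}, and for cubic hypersurfaces of large dimension \cite{PS}. For the original problem, Siksek \cite[Theorem 1]{Si} proved that $r(S,K)=1$ if $\#K\ge13$ and $S$ contains two skew $K$-lines. Cooley extended this to smaller fields \cite{Co1}, and treated surfaces with one line over most finite fields by counting points \cite{Co2}. We remove the second line over number fields.

\begin{thm}\label{thm:mw}
Let $K$ be a number field and let $S$ be a smooth cubic surface over $K$ containing a $K$-line. Then there is a finite set $B\subset S(K)$ with $\Sec(B)=S(K)$. In particular, $r(S,K)<\infty$.
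\end{thm}

Siksek's argument rests on the rational parametrization given by the two lines. A surface with one line is in general not $K$-rational, since contracting the line usually leaves a minimal del Pezzo surface of degree $4$. Nor is the number of generators bounded. Consider
\[
S_M : x^3+y^3+z(z^2+Mw^2)=0,
\]
where $M$ is a product of $s$ distinct primes $p\equiv1\pmod 3$ modulo which $2$ is a cube. Siksek \cite[Theorem 2]{Si} proved that $r(S_M,\Q)\ge2s$, and left open whether it is finite. As $S_M$ contains the line $x+y=z=0$, we now have
\[
2s\le r(S_M,\Q)<\infty .
\]
It also follows from Theorem~\ref{thm:mw} and \cite[Section 4]{Si} that the group $H_S^0(K)$ introduced there is finite for every $S$ as in the theorem.

We deduce Theorem~\ref{thm:mw} from a stronger statement. Call a subset of $S(K)$ {\em large} if it is closed, Zariski dense, and contains the $K$-points of every $K$-line on $S$.

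\begin{thm}\label{thm:finite}
Let $K$ and $S$ be as in Theorem~\ref{thm:mw}. Then $S(K)$ has only finitely many large subsets. In particular, only finitely many of the sets $\spn(B)$ are Zariski dense in $S$.
\end{thm}

The statement one would most like is Theorem~\ref{thm:mw} for all smooth cubic surfaces over number fields. We do not prove it: our method needs the pencil of conics residual to a line. The method also uses the arithmetic of number fields throughout, and as presented it gives no explicit bound for $\#B$.

Here is the plan. In Section~\ref{sec:geom} we contract the line and study the lines on the quadrics through the resulting quartic surface $X$. They give commuting correspondences on $X$. These were suggested by the Hecke correspondences on $X$ as a moduli space of parabolic bundles \cite{DP}, and their commutation is akin to the three-dimensional consistency of \cite{ABS}. Section~\ref{sec:sat} restates the secant process in these terms. In Sections~\ref{sec:pgl} and~\ref{sec:group} we let closed paths of such lines act on a conic over a cubic field, and show by the theorems of Vaserstein and Serre that the orbits are determined by local conditions. In Sections~\ref{sec:conics} and~\ref{sec:prop} we show that two suitably close rational points come from a single orbit. This step uses pure spinors. Their connection with quartic del Pezzo surfaces is known from the theory of universal torsors \cite{SS}; see \cite{TZ} for the rationality of those torsors, which we do not need. The theorems are proved in Section~\ref{sec:proofs}.

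\section{Some Geometry}\label{sec:geom}

In this section the ground field has characteristic $\ne2$. Let $X\subset\PP^4$ be a smooth intersection of two quadrics, and $Q_s$ ($s\in\PP^1$) the pencil of quadrics through it. The discriminant $\Delta$ of the pencil has five distinct roots $\theta_i$, and over the algebraic closure we may write
\[
Q_s : \sum_{i=1}^5 (s-\theta_i)z_i^2=0.
\]
We write $\TT_P$ for embedded tangent spaces.

Let $o$ be a rational point lying on no line of $X$. In coordinates with $o=(0:0:0:0:1)$, the equation of $Q_s$ is $x_4b_s+q_s=0$, where $b_s$ and $q_s$ are forms in $x_0,\dots,x_3$. Projection from $o$ identifies the blow-up of $X$ at $o$ with the smooth cubic surface
\[
S : b_sq_{s'}-b_{s'}q_s=0 \qquad (s\ne s'),
\]
and the exceptional curve with the line $\ell : b_s=b_{s'}=0$. Every smooth cubic surface with a rational line arises in this way. We identify $X\setminus\{o\}$ with $S\setminus\ell$. The lines of $X$ are then the lines of $S$ skew to $\ell$. The plane $\Pi_s : b_s=0$ cuts out $\ell$ and the conic $C_s : b_s=q_s=0$. These conics are the fibres of a morphism $\pi:S\to\PP^1$, and $C_s$ is smooth exactly when $Q_s$ is.

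We call $o$ {\em general} if, in addition, no $z_i$ vanishes at $o$. Then the vertex of $Q_{\theta_i}$ is not in $\TT_oX$, so the singular point of $C_{\theta_i}$ is not on $\ell$.

An {\em edge with label $s$} is a line $m\not\subset X$ lying on a smooth quadric $Q_s$. Its {\em ends} are the points $P$, $P'$ with $m\cdot X=P+P'$; they may coincide. If $Q_s$ is smooth, the lines on $Q_s$ through $P\in X$ form a smooth conic $C_s(P)$, in the plane of all lines tangent to $Q_s$ at $P$. Projection from $o$ identifies $C_s(o)$ with $C_s$.

\begin{lem}\label{lem:proj}
Let $m$ be an edge with label $s$ and ends $P$, $P'\ne o$. Its projection from $o$ is a line not contained in $S$, which cuts out $P+P'+R$ with $R\in C_s$.
\end{lem}
\begin{proof}
On $m$ we have $q_s=-x_4b_s$, so the equation of $S$ restricts to $b_s(x_4b_{s'}+q_{s'})$. The second factor cuts out $P+P'$. The first is not identically zero, since every line on the cone $Q_s\cap\TT_oQ_s$ passes through $o$. At its zero, $q_s$ vanishes too.
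\end{proof}

Let $m$ be an edge with label $s$ and ends $P$, $P'$, and let $Q_x$ be another smooth quadric of the pencil. For $n\in C_x(P)$, the plane spanned by $m$ and $n$ meets $Q_x$ in $n+n'$. The line $n'$ passes through $P'$, because $m\cdot Q_x=P+P'$. We call $n'$ the {\em transport} of $n$ along $m$. Transport is an isomorphism $C_x(P)\to C_x(P')$. Indeed, if $P\ne P'$ it comes from identifying both conics with $Q_x\cap\TT_PQ_x\cap\TT_{P'}Q_x$. If $P=P'$ then $m$ is a point in the plane of $C_x(P)$, and transport is the involution with centre $m$.

Given edges $m_1,\dots,m_r$ through $P$ with distinct labels, to {\em move along $m_i$} is to replace $P$ by the other end of $m_i$, and the remaining edges by their transports.

\begin{lem}\label{lem:cube}
Suppose these edges and $P$ are defined over a field of characteristic $0$ over which $X$ has no line. Then the result of several moves does not depend on their order.
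\end{lem}
\begin{proof}
The hypothesis ensures that all transports are again edges. It suffices to compare the two orders of moving along $m_1$ and $m_2$ when $r=3$. The configurations $(P,m_1,m_2,m_3)$ form an irreducible variety, and both composites are morphisms on the open set where no line involved lies in $X$. So we may take the configuration to be generic.

Let $R_i$ be the other end of $m_i$. Then $P,R_1,R_2,R_3$ are general points on a smooth hyperplane section of $X$. This is a curve of genus $1$; let $\eta$ be its hyperplane class. The transport of $m_j$ along $m_i$ joins $R_i$ to the point $R_{ij}\sim\eta-P-R_i-R_j$. After moving along $m_1$ and then $m_2$ we are at $R_{12}$, and the remaining edge joins $R_{12}$ to
\begin{equation}\label{eqn:cube}
R_{123}\sim\eta-R_1-R_{12}-R_{13}\sim R_1+R_2+R_3+2P-\eta .
\end{equation}
This is symmetric in the indices.
\end{proof}

We write $\rho_c$ for the involution of a smooth plane conic with centre $c$. Suppose $c$, $c'$ lie on a line meeting the conic in distinct points $\alpha$, $\overline\alpha$. Then $\rho_c$ swaps $\alpha$ and $\overline\alpha$, and $\rho_c\rho_{c'}$ fixes them with multipliers $\mu^{\pm1}$, where $\mu$ is the cross-ratio
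\begin{equation}\label{eqn:mult}
\mu=\frac{(\alpha-c)(\overline\alpha-c')}{(\overline\alpha-c)(\alpha-c')}.
\end{equation}
This is immediate for the conic $uv=1$ and the line at infinity.

Let $a\in X$ lie on no line of $X$, and let $\ell_a$ be the pencil of lines tangent to $X$ at $a$. Each of them lies on exactly one $Q_s$, which defines a double cover $\pi_a:\ell_a\to\PP^1$. For $a=o$ this is $\pi|_\ell$. If $Q_x$ is smooth then $\ell_a$ is a line in the plane of $C_x(a)$, and it meets that conic in $\pi_a^{-1}(x)$.

\begin{lem}\label{lem:genus5}
Let $Q_x$ be smooth. The double cover of $X$ with fibres $\pi_a^{-1}(x)$ is branched along a smooth curve of genus $5$.
\end{lem}
\begin{proof}
We may suppose $x\ne\infty$ and use the coordinates $z_i$. The line $\ell_a$ is the polar of the point with coordinates $a_i/(x-\theta_i)$. So the discriminant of $\pi_a^{-1}(x)$ is, up to a constant and squares, $\sum a_i^2/(x-\theta_i)$. Its divisor on $X$ is given by $\sum\theta_i^ja_i^2/(x-\theta_i)=0$ for $j=0,1,2$. All $3\times3$ minors of the coefficient matrix are non-zero, so this is a smooth intersection of three quadrics.
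\end{proof}

\section{Large Sets and Saturated Sets}\label{sec:sat}

From now on $K$ is a number field. Let $\ell$ be a $K$-line on $S$. By joining points of $C_s$ to points of $\ell$ we see the following.
\begin{enumerate}
\item[($*$)] If $C_s$ is smooth, a closed set containing $\ell(K)$ and a point of $C_s\setminus\ell$ contains $C_s(K)$.
\end{enumerate}
Also, for two distinct smooth fibres the map $\circ:C_s\times C_{s'}\dashrightarrow S$ is dominant, since their projections from a general point of $S$ meet.

The next proof recovers a field from two group laws on a line, an idea taken from \cite{Ma3}.

\begin{lem}\label{lem:start}
There is a finite set $B$ such that $\Sec(B)$ is large.
\end{lem}
\begin{proof}
We treat one $K$-line $\ell$ at a time, and write $A=\Sec(B)$. Choose smooth fibres $C_1$, $C_2$, each meeting $\ell$ in two distinct $K$-points. In a suitable coordinate $u$ on $\ell$ these are $\{0,\infty\}$ and $\{\alpha,\beta\}$. Let $G_1$, $G_2\subset\PGL_2(K)$ be the groups fixing these pairs pointwise. Put three $K$-points of each $C_i\setminus\ell$ into $B$.

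Let $O_1$, $O_2$, $O_3\in A\cap(\ell\setminus C_i)$, and let $\gamma\in G_i$ send $O_2$ to $O_1$. By \eqref{eqn:mult}, $\rho_{O_1}\rho_{O_2}\rho_{O_3}=\rho_{\gamma O_3}$ on $C_i$. This involution preserves $A\cap(C_i\setminus\ell)$ and moves some point $R$ of that set, so $\gamma O_3=R\circ\rho_{\gamma O_3}(R)\in A$. Thus $\gamma$ preserves $A\cap\ell$. By enlarging $B$ we can therefore make any given element of the group $\langle G_1,G_2\rangle$ preserve $A\cap\ell$.

Fix $\gamma\in G_2$ with $\gamma0$, $\gamma\infty\notin\{0,\infty\}$. For general $\delta\in G_1$ there is $\gamma'\in G_2$ such that $\gamma'\delta\gamma$ fixes $\infty$. It does not fix $0$, because the cross-ratio of $\delta\gamma0$, $\delta\gamma\infty$, $\alpha$, $\beta$ varies with $\delta$. Its commutator with $u\mapsto-u$ is a non-trivial translation. Conjugating by $G_1$, we find $u\mapsto u+1$ in $\langle G_1,G_2\rangle$.

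Enlarge $B$ so that this translation preserves $A\cap\ell$, and add the points $0$, $\infty$, $\pm1$ and a primitive element of $K$. Then $(A\cap\ell)\setminus\{\infty\}$ is closed under multiplication, division and adding $1$. So it is a field, and equals $K$. By ($*$), $A$ contains $C_1(K)$ and $C_2(K)$, and hence is Zariski dense.
\end{proof}

Call a set $A\subseteq X(K)$ {\em saturated} if, whenever two $K$-edges have the same label and three of their four ends lie in $A$, so does the fourth.

\begin{lem}\label{lem:sat}
Suppose $X$ has no $K$-line, and let $A\subseteq S(K)$ be large.
\begin{enumerate}
\item[(i)] If $C_s$ is smooth and meets $A$, then $C_s(K)\subseteq A$.
\item[(ii)] The image of $A$ in $X(K)$ is saturated.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By ($*$) we may suppose that $C_s$ contains a point $O\in\ell(K)$. Take general $P$, $P'\in A$. By the group law on the plane section through $O$, $P$, $P'$, the point
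\[
\bigl((O\circ P)\circ(O\circ P')\bigr)\circ(P\circ P')\in A
\]
is the third point on the tangent to that section at $O$. It lies on $C_s\setminus\ell$, so ($*$) applies.

(ii) We write $A$ for the image too. Call $s$ {\em full} if $C_s$ is smooth and meets $A$. There are infinitely many full $s$. For each of them, Witt's theorem gives infinitely many $K$-edges with label $s$ through any point of $X(K)$. Let $m$ be a $K$-edge with label $s$ and ends $P\in A$ and $P'$. It is enough to show that $P'\in A$ if and only if $s$ is full.

Suppose $s$ is full. If $o\in m$ then $P'\in A$ by (i). If $o\notin m$ and $P\notin C_s$ then $P'=P\circ R\in A$ by Lemma~\ref{lem:proj}. In the remaining case choose a full $s'\ne\pi(P),\pi(P')$, a $K$-edge $n\in C_{s'}(P)$, and its transport $n'$ along $m$. By Lemma~\ref{lem:cube}, the other ends $P_1$ of $n$ and $P_1'$ of $n'$ are the ends of a $K$-edge with label $s$. They lie on the hyperplanes $\TT_PQ_{s'}$ and $\TT_{P'}Q_{s'}$. These miss $o$, so they meet the images of $C_s$ and $C_{s'}$ in finite sets. Hence we can choose $n$ with $P_1\notin C_s$ and $P_1'\notin C_{s'}$. The cases already treated show in turn that $P_1$, $P_1'$ and $P'$ lie in $A$.

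Conversely, suppose $P'\in A$. If $P'=P$, replace $m$ by its transport along a general $K$-edge $n$ through $P$ with a full label $s'\ne s$. The new ends are the other ends of $n$ and $\rho_m(n)$. They are distinct, and they lie in $A$ by the previous paragraph. So assume $P\ne P'$. Then $C_s$ contains an end of $m$ if $o\in m$, and contains $P\circ P'$ otherwise. Thus $s$ is full.
\end{proof}

The following proposition is the heart of the paper. Its proof occupies Sections~\ref{sec:pgl}--\ref{sec:prop}.

\begin{prop}\label{prop:main}
Suppose $X$ has no $K$-line, and let $o\in X(K)$ be general. Call two points of $X(K)$ equivalent if they belong to the same saturated sets containing $o$. Then there are a dense open $X^0\subset X$ and a finite set $\Sigma$ of places of $K$ such that every point of $\prod_{v\in\Sigma}X^0(K_v)$ has a neighbourhood meeting only finitely many equivalence classes.
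\end{prop}

\section{Subgroups of $\PGL_2$}\label{sec:pgl}

Let $F$ be a number field. We need the following result.

\begin{thms} (Vaserstein \cite{Va}, Liehl \cite{Li}, Serre \cite{Se})
Let $\cS$ be a finite set of places of $F$ containing the Archimedean places and at least one finite place. Let $\mathfrak a$ be a non-zero ideal of the ring $\OO_\cS$ of $\cS$-integers. Then the upper and lower unipotent matrices with off-diagonal entry in $\mathfrak a$ generate a subgroup of finite index in $\SL_2(\OO_\cS)$, and every subgroup of finite index contains a principal congruence subgroup.
\end{thms}

Let $\Gamma$ be a subgroup of $\PGL_2(F)$. Call a finite place $w$ of $F$ {\em hyperbolic} if $\tr^2/\det$ fails to be $w$-integral for some element of $\Gamma$. Such an element is diagonalizable over $F_w$, and its multiplier is not a unit.

\begin{lem}\label{lem:open}
Suppose that
\begin{enumerate}
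\item[(a)] some point of $\PP^1(F)$, not fixed by $\Gamma$, has a non-abelian stabilizer whose multipliers generate the field $F$ and are not all units;
\item[(b)] the hyperbolic places have Dirichlet density $1$.
\end{enumerate}
Give $\PP^1(F)$ the topology induced by $\prod\PP^1(F_w)$, the product being over the non-hyperbolic finite places. Then every orbit of $\Gamma$ is open, and hence closed.
\end{lem}
\begin{proof}
Take the point in (a) to be $\infty$, and another point of its orbit to be $0$. The translations in $\Gamma$ form a non-zero module over the ring generated by the multipliers. Suitable finitely many multipliers and their inverses generate a subring of finite index in some $\OO_\cS$, with $\cS$ as in the theorem. So the translations include a non-zero ideal of $\OO_\cS$, and the same holds at $0$. By the theorem, the preimage $\widetilde\Gamma\subseteq\SL_2(F)$ of $\Gamma$ contains a principal congruence subgroup.

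Let $\A^\cS$ be the ad\`eles of $F$ away from $\cS$. By strong approximation the closure $\Omega$ of $\widetilde\Gamma$ in $\SL_2(\A^\cS)$ is open, and $\widetilde\Gamma=\Omega\cap\SL_2(F)$. Let $w\notin\cS$ be hyperbolic. The open subgroup $\Omega\cap\SL_2(F_w)$ is normalized by an element with non-unit multiplier. It therefore contains the unipotent groups at both fixed points of that element, and so equals $\SL_2(F_w)$.

Let $\ee$, $\ee'\in F^2$ be non-zero. For almost all $w$, the group $\Omega$ contains $\SL_2(\OO_w)$, which is transitive on $\PP^1(F_w)$. So if the point $[\ee']$ is close enough to $[\ee]$ in the given topology, then $c\,\ee'\in\Omega\ee$ for some id\`ele $c$. The id\`eles $c_1$ with $c_1\ee\in\Omega\ee$ form an open subgroup $I$, which contains $F_w^*$ for all hyperbolic $w\notin\cS$. By (b) every ray class contains a hyperbolic prime, so $F^*I$ is the whole id\`ele group away from $\cS$. Thus we may take $c\in F^*$.

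Choose $\gamma\in\SL_2(F)$ with $\gamma\ee=c\,\ee'$, and let $G\cong\mathbb{G}_a$ be the stabilizer of $\ee$. Then $\gamma\in\Omega\,G(\A^\cS)=\Omega\,G(F)$. Hence $c\,\ee'\in\widetilde\Gamma\ee$.
\end{proof}

\section{A Group Acting on Cubic Points}\label{sec:group}

In Sections~\ref{sec:group}--\ref{sec:prop}, $X$ and $o$ are as in Proposition~\ref{prop:main}, and $S$ is the projection of $X$ from this point $o$. Choose a coordinate $T$ on $\PP^1$ for which $C_\infty$ is smooth and meets $\ell$ in two distinct $K$-points. After a linear change of coordinates, $S$ has an affine equation
\begin{equation}\label{eqn:S}
\varphi(y):=y_0^2+Ty_0y_1+dy_1^2+l(y)+e=0.
\end{equation}
Here $d\in K^*$, the linear form $l$ has coefficients of degree $\le2$ in $T$, and $e$ has degree $\le3$ in $T$. On $\ell$ we have $T=\tau+d/\tau$, where $\tau=-y_0/y_1$. The polynomial $\Delta(T)$ has degree $5$. It is prime to $g=T^2-4d$, because $o$ is general.

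Fix a finite set $\Sigma$ of places, containing those above $2$ and $\infty$, such that $\OO_\Sigma$ is a principal ideal domain and all these data have good reduction, with the same geometric properties, outside $\Sigma$. We also put into $\Sigma$ every place whose residue field $\F_v$ is smaller than a certain absolute constant. This allows us to apply the Lang-Weil estimates \cite{LW} to varieties of bounded degree over $\F_v$, for all $v\notin\Sigma$.

In this section $h\in K[T]$ is an irreducible cubic, prime to $\Delta$, such that $X$ has no line over its splitting field. Let $x$ be a root of $h$, let $F=K(x)$, and suppose $C_x(F)\ne\emptyset$.

Let $P\in X(K)$. An $F$-point $L$ of $C_x(P)$ gives three conjugate edges through $P$. Let $\sigma(L)$ be the point reached by moving along all three. By Lemma~\ref{lem:cube} it does not depend on the order, so $\sigma(L)\in X(K)$.

A {\em pivot} is either $o$, or a point $a\in S(K)$ that lies on no line of $S$ and has $\pi(a)\in\pi(\ell(K))$. For a pivot $a\ne o$ we identify $C_x(a)$ with $C_x$ by transport along the edge $oa$. This identifies the planes of the two conics, and sends a line tangent to $S$ at $a$ to its intersection with $\Pi_x$. Thus $\ell_a$ becomes $\TT_aS\cap\Pi_x$. Let
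\[
\Gamma\subseteq\operatorname{Aut}(C_x)\cong\PGL_2(F)
\]
be generated by the $\rho_c$, where $a$ is a pivot and $c\in\ell_a(K)$ is an edge.

\begin{lem}\label{lem:inv}
If $L\in C_x(F)$ and $\gamma\in\Gamma$, then $\sigma(L)$ and $\sigma(\gamma L)$ are equivalent.
\end{lem}
\begin{proof}
Let $A$ be a saturated set containing $o$. It contains every pivot $a$, since $oa$ has the same label as a $K$-edge with both ends at $o$. So $\gamma$ is a composite of transports along $K$-edges with both ends in $A$.

Let $m$ be such an edge, carrying $L_1$ to $L_2$. Apply Lemma~\ref{lem:cube} to $m$ and the three conjugates of $L_1$. Moving along those conjugates turns $m$ into an edge that does not depend on their order, and so is defined over $K$. It has the same label as $m$, and its ends are $\sigma(L_1)$ and $\sigma(L_2)$. Hence one of these lies in $A$ if and only if the other does.
\end{proof}

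Suppose $\pi_a^{-1}(x)=\Spec D$, and let $\beta\mapsto\overline\beta$ be the conjugation of this quadratic \'etale $F$-algebra. Let $\beta\in D^*$ act on $C_x$ by fixing $\ell_a\cap C_x$ with multiplier $\beta/\overline\beta$. By Hilbert's Theorem 90 this action is transitive on the $F$-points of $C_x\setminus\ell_a$. By \eqref{eqn:mult}, if $\tau$ is a coordinate on $\ell_a$, the products $\rho_c\rho_{c'}$ are given by the elements
\begin{equation}\label{eqn:quot}
(\tau-c)/(\tau-c')\in D^*.
\end{equation}
The same holds over completions. For $a=o$ we have $D=K[\tau]/(f)$, with $f=\tau^3h(\tau+d/\tau)$.

\begin{lem}\label{lem:stab}
The group $\Gamma$ satisfies condition (a) of Lemma~\ref{lem:open}.
\end{lem}
\begin{proof}
Let $Y$ be the Weil restriction of $C_x$ to $K$. Geometrically it is the product of three fibres of $\pi$. Let $\Gamma_0\subseteq\Gamma$ be generated by the $\rho_c\rho_{c'}$ for the pivot $o$, and fix an $F$-point $L_0$ of $C_x\setminus\ell$. Products of six elements \eqref{eqn:quot} give a dominant map from $\A^{12}$ to $D^*$, since a general residue class modulo $f$ is a quotient of monic sextics. Hence $\Gamma_0L_0$ is Zariski dense in $Y$, and also in the Weil restriction of $Y$ to $\Q$.

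{\em An element fixing $L$.} The lines meeting all three fibres form a family of dimension at most $1$, so a general $L\in Y(K)$ spans a general $K$-plane $\Pi$. Let $O=\Pi\cap\ell$, let $a$ be the second point of $\Pi\cap C_{\pi(O)}$, and let $c=\Pi\cap\TT_aS\cap\Pi_x$. Then $a$ is a pivot, and $\gamma_L=\rho_O\rho_c$ lies in $\Gamma$. Both centres lie on the line $\Pi\cap\Pi_x$, which meets $C_x$ in $L$ and $L^*=\rho_OL$. So $\gamma_L$ fixes $L$ and $L^*$. Its multiplier $\mu(L)$ at $L$ is a rational function on $Y$, defined over $F$.

Over $\overline\Q$ the Weil restriction to $\Q$ is a product of conics, indexed by the embeddings $\iota$ of $F$, and $\mu$ has a conjugate $\mu_\iota$ for each $\iota$. Replace the coordinate $L_\iota$ by $L_\iota^*$. This changes none of the planes, so it inverts $\mu_\iota$ and preserves the other conjugates.

{\em The multipliers.} We claim that $\mu$ is not identically $\pm1$. First, $\mu=1$ would mean $c=O$, whereas the chord $Oa$ is not tangent to $S$ at $a$. Next, $\mu=-1$ would put $c$ on the polar of $O$ with respect to $C_x$. Rotating $\Pi$ about $Oa$, we would find that this polar is $\TT_aS\cap\Pi_x$, for general $a\in C_{\pi(O)}$. But $\TT_aS$ meets $\ell$ where the tangent to $C_{\pi(O)}$ at $a$ does, and this point moves with $a$. This proves the claim.

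By the previous two paragraphs, the $\mu_\iota$ are non-constant and pairwise distinct. So for general $L\in\Gamma_0L_0$ the number $\mu(L)$ has distinct conjugates, and generates $F$. To obtain a non-unit, pull $\mu$ back to a general $K$-line in $\A^{12}$. Choose a place of $K$ that splits completely in a finite extension containing $F$ and a zero of this function, and take a $K$-point of the line close to that zero. For $L=\delta L_0$, the value $\mu(L)$ is the multiplier of $\delta^{-1}\gamma_L\delta$, which fixes $L_0$.

{\em The stabilizer is not abelian.} The other fixed point of $\delta^{-1}\gamma_L\delta$ is $\delta^{-1}\rho_O\delta L_0=\delta^{-2}\rho_OL_0$. If the stabilizer of $L_0$ were abelian, this would be one point $L_1\notin\ell$ for all general $\delta\in\Gamma_0$. The points $\delta^2L_1$ would then lie on the curve $\{\rho_OL_0 : O\in\ell\}$. But they are dense in the threefold $Y$.
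\end{proof}

\begin{lem}\label{lem:hyp}
Let $w$ be a place of $F$ above $v\notin\Sigma$, at which $x$ reduces to a point $\overline x\in\PP^1(\F_v)$. Suppose that $\overline x$ is not a root of $\Delta$, or that $\overline x\in\pi(\ell(\F_v))$. Then $w$ is hyperbolic. In particular, $\Gamma$ satisfies condition (b) of Lemma~\ref{lem:open}.
\end{lem}
\begin{proof}
It is enough to find a pivot $a$ whose reduction lies on no line of $X$, and for which $\pi_a^{-1}(\overline x)$ consists of two distinct $\F_v$-points. Indeed, if $c$ reduces to one of them and $c'$ to neither, then \eqref{eqn:mult} is not a unit at $w$.

If $\overline x$ is a root of $\Delta$, take $a=o$. Otherwise, note that pivots come from the $K$-points of $S'=S\times_{\PP^1}\ell$. This surface is birational to $\A^2$, compatibly with reduction: the parameters are a point of $\ell$ and a line tangent to $S$ there. The double cover $S'\to S$ is branched along two conics. So its fibre product with the cover of Lemma~\ref{lem:genus5}, taken for $\overline x$ over $\F_v$, is geometrically irreducible. By Lang-Weil it has an $\F_v$-point outside any given curve of bounded degree. Lifting the two parameters to $K$ gives $a$.

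The last assertion follows because the hypothesis holds at almost all places of degree $1$.
\end{proof}

Let $v\notin\Sigma$. We call a cubic polynomial {\em good at $v$} if, once it is scaled to be primitive, every root that it shares with $\Delta$ modulo $v$ lies in $\pi(\ell(\F_v))$. For any finite place $v$, we say that $L$, $L'\in C_x(F)$ are {\em linked at $v$} if some product of maps $\rho_c\rho_{c'}$, with $c$, $c'\in\ell(K_v)$, carries $L$ to $L'$ over $F\otimes K_v$.

\begin{prop}\label{prop:orbit}
Suppose $h$ is good at every $v\notin\Sigma$, and $L$, $L'\in C_x(F)$ are linked at every finite $v\in\Sigma$. Then $L'\in\Gamma L$.
\end{prop}
\begin{proof}
Let $w$ be a non-hyperbolic place above $v\notin\Sigma$. By Lemma~\ref{lem:hyp} and goodness, the reduction of $x$ has degree $2$ or $3$ over $\F_v$ and is not a root of $\Delta$. As $h$ is a cubic, there is at most one such $w$ above $v$. It is unramified, and $\OO_w=\OO_v[x]$.

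Choose a pivot $a\ne o$ such that, modulo $w$, it lies on no line of $S$, the fibre $\pi_a^{-1}(x)$ is reduced, and $\TT_aS$ contains neither $L$ nor $L'$. This only requires the two parameters to avoid a curve of bounded degree. The ring of integers of $D\otimes_FF_w$ is then $\OO_v[\tau]/(f)$, where $f$ is monic of degree $\le6$, is separable modulo $v$, and has no root in $\F_v$. Since $L$ and $L'$ are integral points of $C_x\setminus\ell_a$, some unit of this ring carries $L$ to $L'$.

We claim that the units are generated by the elements \eqref{eqn:quot} with $c$, $c'\in\OO_v$. If $\chi$ is a non-trivial character of $(\F_v[\tau]/(f))^*$, then Weil's bound \cite[Chapter 4]{Ro} gives
\[
\Bigl|\sum_{c\in\F_v}\chi(\tau-c)\Bigr|\le(\deg f-1)\sqrt{\#\F_v}<\#\F_v .
\]
So $\chi$ is not trivial on all the quotients, and the claim holds modulo $v$. Now let $\beta\equiv1\pmod v$. Let $f_0$ be a product of $\deg f$ monic linear factors that are distinct modulo $v$. The monic polynomial $f_1$ of the same degree with $f_1\equiv\beta f_0\pmod f$ splits by Hensel's Lemma, and $\beta=f_1/f_0$. This proves the claim.

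Thus for every finite $v$ there are a pivot $a_v$ and a word of even length in the $\rho_c$, $c\in\ell_{a_v}(K_v)$, carrying $L$ to $L'$ at all non-hyperbolic places above $v$. Given finitely many $v$, replace the centres in the word for $v$ by $K$-points that approximate them at $v$, and that approximate one fixed $K$-point at the other given places. The new word is close to the identity at those other places. The product of the new words is an element of $\Gamma$ taking $L$ close to $L'$ at all the places concerned. So $L'$ is in the closure of $\Gamma L$, and we apply Lemma~\ref{lem:open}.
\end{proof}

\section{Tangent Conics and Spinors}\label{sec:conics}

We now construct cubic points $L$ for which $\sigma(L)$ lies on a prescribed fibre. We work over a field $k$ containing either $K$ or some $\F_v$ with $v\notin\Sigma$.

Let $\overline\tau=d/\tau$, and let $N$ be the norm from $k[\tau^{\pm1}]$ to $k[T]$. Write $y=y_0+y_1\tau$, so that the quadratic part of \eqref{eqn:S} is $N(y)$. Completing the square gives
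\[
\varphi(y)=N(y-y_*)+\kappa\Delta/g,\qquad \kappa\in k^*,\quad gy_*\in\langle\tau^{-3},\dots,\tau^4\rangle .
\]
Let $W=\langle\tau^{-1},\dots,\tau^3\rangle\oplus\langle1,\tau\rangle$. For $\xi=(\xi_1,\xi_0)\in W$ put
\begin{equation}\label{eqn:N}
\cN(\xi)=N(\xi_1)+l(\xi_1\overline{\xi_0})+eN(\xi_0)=N(\xi_1-y_*\xi_0)+\frac{\kappa\Delta}{g}N(\xi_0).
\end{equation}
This is a polynomial in $T$ of degree $\le4$, and it equals $N(\xi_0)\varphi(\xi_1/\xi_0)$ if $\xi_0\ne0$. For $P=(t,y)\in S\setminus\ell$ let
\[
W_P=\{\xi\in W : \xi_1\equiv y\xi_0 \bmod (T-t)\}.
\]
This space has dimension $5$. If $\lambda$ is a linear polynomial vanishing at $t$, then $h_P=\cN/\lambda$ is a quadratic map from $W_P$ to the space of polynomials of degree $\le3$. Its dependence on the choice of $\lambda$ will matter later.

We regard $y$, $\xi_1$, $\xi_0$ as sections of line bundles of degrees $3$, $4$, $1$ on $\ell$, and $\cN(\xi)$, $\lambda$ as binary forms. The total space of the direct image of the first bundle is $\PP^3\setminus\ell$. Thus $W_P$ and $h_P$ are also defined when $t=\infty$, and they commute with reduction provided $P$ does not reduce to a point of $\ell$.

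Let $\cI$ be the variety of pairs $(P,\xi)$ with $\xi\in W_P$. It is a vector bundle over $S\setminus\ell$. At a root $x$ of $h_P(\xi)$ with $N(\xi_0)(x)\ne0$, the value of $\xi_1/\xi_0$ is a point $L_\xi$ of $C_x$.

\begin{lem}\label{lem:sigma}
In characteristic $0$, for $(P,\xi)$ in a dense open subset of $\cI$, the polynomial $h_P(\xi)$ is a separable cubic prime to $g\Delta N(\xi_0)$, and $\sigma(L_\xi)\in C_{\pi(P)}\setminus\ell$.
\end{lem}
\begin{proof}
If the section $\xi_0\ne0$ does not divide $\xi_1$, then
\begin{equation}\label{eqn:conic}
T\mapsto\bigl(N(\xi_0):TN(\xi_0):\xi_1\overline{\xi_0}\bigr)
\end{equation}
parametrizes a smooth conic in $\PP^3$; the last entry stands for two coordinates. The equation of $S$ restricts to $N(\xi_0)^2\cN(\xi)$, so the conic is tangent to $S$ where it meets $\ell$. Conversely, a smooth conic that is not coplanar with $\ell$ and is tangent to $S$ at a point of $\ell$ has a parametrization $(n:Tn:y)$ with $n$ linear and $n\mid N(y)$. Then $y$ vanishes at a point of $\ell$ above the zero of $n$, so the parametrization has the form \eqref{eqn:conic}.

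Let $E$ be a general plane section, with hyperplane class $H$, meeting $\ell$ at $O$. Through three general points $R_i\in E$ there is a conic tangent to $E$ at $O$. Its last intersection with $E$ is the point $P\sim2H-2O-\sum R_i$. As $\cI$ is irreducible, a general pair $(P,\xi)$ arises in this way, with $L_\xi=(R_1,R_2,R_3)$. This gives the first assertion. On $X$ the curve $E$ is a hyperplane section with $\eta=H+O$, and $O$ becomes $o$. By \eqref{eqn:cube},
\[
\sigma(L_\xi)\sim\sum R_i+O-H\sim H-O-P .
\]
So $\sigma(L_\xi)=O\circ P$, which lies on the same fibre as $P$.
\end{proof}

Let $V=k[\tau^{\pm1}]/(\Delta)$, a quadratic \'etale algebra over $k[T]/(\Delta)$. Define
\[
j:W\to V,\qquad j(\xi)=\xi_1-y_*\xi_0 .
\]
By \eqref{eqn:N}, $N(j\xi)\equiv\cN(\xi)\pmod\Delta$. Over $\overline k$ an element $u\in V$ has ten coordinates $u_i^\pm$, its values at the two points of $\ell$ above each $\theta_i$. If $\xi\ne0$ then $\xi_1\ne y_*\xi_0$, because \eqref{eqn:N} is a polynomial. As $g(\xi_1-y_*\xi_0)\in\langle\tau^{-3},\dots,\tau^5\rangle$ has at most eight zeros,
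\begin{equation}\label{eqn:two}
\text{$j(\xi)$ has at least two non-zero coordinates if $\xi\ne0$.}
\end{equation}

Give $V$ the quadratic form $\sum u_i^+u_i^-/\Delta'(\theta_i)$. It vanishes at $u$ exactly when $N(u)$ is represented by a polynomial of degree $\le3$. We recall some facts about its {\em Lagrangians}, or isotropic subspaces of dimension $5$, over $\overline k$ \cite[Chapter III]{Ch}. They form two families, and two Lagrangians are in the same family exactly when their intersection has odd dimension. For $\epsilon\in\{\pm\}^5$ let $V_\epsilon$ be the Lagrangian on which all $u_i^{-\epsilon_i}$ vanish. A Lagrangian $U$ has sixteen homogeneous {\em spinor coordinates} $\psi_\epsilon$, indexed by those $\epsilon$ for which $V_\epsilon$ is in its family. This is a parity condition on $\epsilon$.
\begin{enumerate}
\item[(S1)] $\psi_\epsilon\ne0$ if and only if $U\cap V_{-\epsilon}=0$. We call $U$ {\em generic} if all $\psi_\epsilon\ne0$.
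\item[(S2)] If the eight $\psi_\epsilon$ with a given value of $\epsilon_i$ vanish, then $U$ contains a coordinate axis.
\item[(S3)] The Lagrangians of one family that contain a given isotropic subspace of dimension $3$ form a line in $\PP^{15}$.
\item[(S4)] Let $U$, $U'$ be in the same family. The invariant $V$-valued pairing of their spinors spans $U\cap U'$ if this has dimension $1$, and vanishes otherwise.
\end{enumerate}
For $\omega\in V^*$, multiplication by $\omega/\overline\omega$ scales $\psi_\epsilon$ by $\prod_n\omega_n^{\epsilon_n}$; here the superscripts name coordinates. So the vector in (S4), for $U$ and $(\omega/\overline\omega)U'$, has coordinates $\omega_i^\pm\Phi_i^\pm$, where
\begin{equation}\label{eqn:Phi}
\Phi_i^\pm=\sum_{\epsilon_i=\pm}c_{i,\epsilon}\,\psi_{\epsilon(i)}\,\psi'_\epsilon\prod_{n\ne i}\omega_n^{\epsilon_n}.
\end{equation}
The $c_{i,\epsilon}$ are non-zero constants, and $\epsilon(i)$ is $\epsilon$ with all signs but the $i$th reversed.

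\begin{lem}\label{lem:Phi}
Let the $\psi_\epsilon$, $\psi'_\epsilon$ be non-zero polynomials in some further variables, possibly constant. Suppose that in each $\Phi_i^\pm$ the eight coefficients have no common factor. Then the ten polynomials $\omega_i^\pm\Phi_i^\pm$ are pairwise coprime.
\end{lem}
\begin{proof}
The polynomial $\Phi_i^\pm$ is linear in each of four pairs $(\omega_n^+,\omega_n^-)$. Its support is the set of sign vectors of one parity in $\{\pm\}^4$. If two factors both involved $\omega$, the support would be a product of two of its projections. But every proper projection is surjective. So $\Phi_i^\pm$ is irreducible. The ten supports are different, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:generic}
Suppose $P$ lies neither on $\ell$ nor on a line of $S$ skew to $\ell$.
\begin{enumerate}
\item[(i)] The map $h_P$ has finitely many zeros in $\PP(W_P)$ over $\overline k$. Hence it is dominant.
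\item[(ii)] If $j':W_P\to V$ is linear and $N(j'\xi)\equiv h_P(\xi)\pmod\Delta$, then $j'$ is injective and its image is a generic Lagrangian.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\xi\ne0$ be a zero, and $t=\pi(P)$. Then $\xi_0\ne0$, and $y=\xi_1/\xi_0$ is a section of $\pi$. If $\xi_0$ divides $\xi_1$, this section is one of the sixteen lines skew to $\ell$. It misses $P$, so $\xi_0$ vanishes at a point of $\ell\cap C_t$. This leaves finitely many possibilities. Otherwise the section is the conic \eqref{eqn:conic}, which determines $\xi$ up to a scalar. It passes through $P$ if $N(\xi_0)(t)\ne0$, and through a point of $\ell\cap C_t$ if not. Only finitely many conics of $S$ pass through a given point.

(ii) The kernel of $j'$ lies in the radical of $\cN$ on $W_P$. But $W_P$ spans $k(\tau)^2$ over $k(T)$, and there $\cN$ is non-degenerate by \eqref{eqn:N}. So the image is isotropic of dimension $5$. The norm vanishes on each $V_\epsilon$, so by (i) the image meets $V_\epsilon$ in dimension $\le1$. It therefore meets those in the opposite family trivially, and (S1) applies.
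\end{proof}

If $\Delta(t)\ne0$ we can choose $\zeta\in V\otimes\overline k$ with $N(\zeta)=\lambda$, and take $j'=\zeta^{-1}j$. We write $U_P=\zeta^{-1}j(W_P)$. The triples $(P,\lambda,\zeta)$ form a connected variety, so all these Lagrangians lie in one family.

\begin{lem}\label{lem:Z}
In characteristic $0$, let $P$, $P'$ lie on no line of $S$. Let $Z$ be the variety of pairs $(\xi,\xi')\in W_P\times W_{P'}$ such that $h_P(\xi)=h_{P'}(\xi')$ and this polynomial is prime to $\Delta$. Then $Z$ is geometrically irreducible, and so is its generic fibre over the space of cubics. At a general point of $Z$, with $z=j\xi/j\xi'$, the space $j(W_P)\cap z\,j(W_{P'})$ has dimension $1$.
\end{lem}
\begin{proof}
Work over $\overline k$. Then $Z$ consists of the $(u,u')\in U_P\times U_{P'}$ with $N(u)=N(u')$ invertible. It is defined by four equations, so its components have dimension $\ge6$. Map it to the torus $\mathbb{G}_m^5$ of elements of norm $1$ by $z=u/u'$. The fibres are open subsets of the spaces $U_P\cap zU_{P'}$.

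Let $J$ be the locus where this space has dimension $\ge3$. By (S4), $J$ lies in each of the sets $\Phi_i^+=\Phi_i^-=0$. By Lemma~\ref{lem:Phi} such a set has dimension $\le3$, and its components are stable under the $i$th factor $\mathbb{G}_m$. A component of $J$ of dimension $3$ would be stable under all five factors, which is absurd. So $\dim J\le2$. Moreover $zU_{P'}=U_P$ for only finitely many $z$, since all spinor coordinates are non-zero. The part of $Z$ over $J$ thus has dimension $\le5$. The rest is a non-empty open subset of a line bundle. This proves that $Z$ is irreducible, and the last assertion.

Taking $P'=P$, we see that the generic fibre of $h_P$ has an irreducible square, so it is geometrically irreducible. The same holds for $h_{P'}$, and the generic fibre of $Z$ is the product of the two.
\end{proof}

\begin{lem}\label{lem:local}
Let $v\notin\Sigma$ and $t\in K$, with $\Delta(t)\ne0$ and $C_t(K_v)\ne\emptyset$. Let $\lambda$ vanish at $t$ and be primitive at $v$. Then there are a $K_v$-point $P$ of $C_t\setminus\ell$ and an element $\zeta\in V\otimes K_v$ such that $N(\zeta)=\lambda$ and $\zeta^{-1}j(W_P)$ has generic reduction.
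\end{lem}
\begin{proof}
We first choose $P$ so that its reduction satisfies the hypothesis of Lemma~\ref{lem:generic}. If the reduction of $C_t$ has a smooth $\F_v$-point, this is possible by Hensel's Lemma. Otherwise every $K_v$-point reduces to the intersection of two conjugate lines. That point is not on $\ell$, so it lies on no third line.

Let $\Lambda$ be the lattice of integral points of $W_P$, and let $\zeta$ generate the fractional ideal of $V\otimes K_v$ generated by $j(\Lambda)$. Over an unramified extension, the ten coordinates of $j'=\zeta^{-1}j$ are primitive linear forms on $\Lambda$. By Lemma~\ref{lem:generic}(i) over $\F_v$, the five quadratic forms $h_P(\xi)(\theta_i)$ are primitive too. Since $h_P\equiv(N(\zeta)/\lambda)N(j')\pmod\Delta$, the element $N(\zeta)/\lambda$ is a unit. It is then the norm of a unit, so we may arrange that $N(\zeta)=\lambda$. Now apply Lemma~\ref{lem:generic}(ii) to the reduction of $j'$.
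\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}

We shall use strong approximation in the following form, due to Cao and Xu and to Wei.

\begin{thms} (See \cite[Lemma 1.8]{HW})
Let $\mathcal{Y}\subset\A^n_K$ be closed of codimension $\ge2$. Let $\Sigma'$ be a sufficiently large finite set of places, and for each finite $v\in\Sigma'$ choose a non-empty open subset of $K_v^n$. Then some point of $\OO_{\Sigma'}^n$ lies in all these sets, and reduces to a point outside $\mathcal{Y}$ at every $v\notin\Sigma'$.
\end{thms}

Let $\cI^0\subset\cI$ be a dense open subset, stable under scaling $\xi$, on which Lemma~\ref{lem:sigma} holds, $P$ lies on no line, $\pi(P)\ne\infty$, and $h_P$ is a submersion at $\xi$. Let $X^0$ be its image. Fix $(P_v)\in\prod_{v\in\Sigma}X^0(K_v)$, and points $(P_v,\xi_v)\in\cI^0(K_v)$.

\medskip\noindent{\bf Step 1: the neighbourhood.}
Let $v\in\Sigma$ be finite. We claim that $(P_v,\xi_v)$ has an open neighbourhood $\mathcal{U}_v\subset\cI^0(K_v)$, stable under scaling, such that $L_\xi$ and $L_{\xi'}$ are linked at $v$ whenever $(P,\xi)$, $(P',\xi')\in\mathcal{U}_v$ have proportional cubics.

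Indeed, let $f$ be the monic sextic attached to their common cubic. In $K_v[\tau]/(f)$ the element
\[
\mu=(\xi_1'/\xi_0'-y_*)\big/(\xi_1/\xi_0-y_*)
\]
has norm $1$, so $\beta=(1+\mu)/2$ satisfies $\beta/\overline\beta=\mu$. Fix a monic sextic $f_0$ with six distinct roots in $K_v$, prime to the sextic attached to $\xi_v$. If $\mathcal{U}_v$ is small then $\beta$ is close to $1$ in the basis $1,\dots,\tau^5$. So the monic sextic $f_1\equiv\beta f_0\pmod f$ is close to $f_0$, and splits over $K_v$. Thus $\beta$ is a product of elements \eqref{eqn:quot}, which proves the claim.

Now choose a neighbourhood of $(P_v)$ so small that the following hold for its points $P$, $P'$, with $t=\pi(P)$ and $t'=\pi(P')$.
\begin{enumerate}
\item[(1)] For all $v\in\Sigma$, the element $(T-t)/(T-t')$ is a square in $K_v[T]/(\Delta)$.
\item[(2)] For finite $v\in\Sigma$, there is $(P,\xi)\in\mathcal{U}_v$ with $\cN(\xi)/(T-t)=\cN(\xi_v)/(T-\pi(P_v))$.
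\end{enumerate}
The second is possible by the Implicit Function Theorem.

For each $K$-point $P$ of the neighbourhood choose $\lambda=\nu(T-t)$ primitive over $\OO_\Sigma$. The class of $\nu$ in $\prod_{v\in\Sigma}K_v^*/K_v^{*2}$ takes finitely many values. Let $P$, $P'$ give the same class. It is enough to prove that they are equivalent. From now on we use these $\lambda$, $\lambda'$ for all points of $C_t$, $C_{t'}$.

\medskip\noindent{\bf Step 2: a family of cubics.}
By (1) and Lemma~\ref{lem:local}, $\lambda/\lambda'$ is everywhere locally a norm from $V$. By the Hasse Norm Theorem, $\lambda/\lambda'=N(z_0)$ for some $z_0\in V^*$. Let $p$, $p'\in\A^2$ be homogeneous coordinates over $K$ for points $R\in C_t\cong\PP^1$ and $R'\in C_{t'}\cong\PP^1$. For general $(p,p',\omega)\in\A^2\times\A^2\times V=\A^{14}$, the equation
\begin{equation}\label{eqn:match}
j(\xi)=z_0\,(\omega/\overline\omega)\,j(\xi'),\qquad \xi\in W_R,\quad \xi'\in W_{R'},
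\end{equation}
has a one-dimensional space of solutions, by (S4) and \eqref{eqn:Phi}. Taking norms, we find that $h_R(\xi)=h_{R'}(\xi')$. Call this cubic $h$.

Over $\overline K$ choose $\zeta$ with $N(\zeta)=\lambda$, and put $\zeta'=\zeta/z_0$. The spaces $W_R$ are distinct, and share the three-dimensional subspace where $\xi_0=0$. By (S3), the spinor coordinates of $U_R$ are linear forms in $p$. They are non-zero by Lemma~\ref{lem:generic}. By (S2) and \eqref{eqn:two}, the eight with a given $\epsilon_i$ have no common zero. The same holds for $U_{R'}$, so Lemma~\ref{lem:Phi} applies. Hence there is a closed $K$-subvariety $\mathcal{Y}\subset\A^{14}$ of codimension $\ge2$, outside which at most one of the ten polynomials $\omega_i^\pm\Phi_i^\pm$ vanishes.

These polynomials are the coordinates of $\zeta^{-1}j(\xi)$, up to a common factor. So for almost all $v$, if the parameters are integral and reduce to a point outside $\mathcal{Y}$, then the primitive multiple of $j(\xi)$ has at most one vanishing coordinate modulo $v$. Being unique, that coordinate belongs to an $\F_v$-point of $\ell$. Since $\lambda h\equiv N(j\xi)\pmod\Delta$, the cubic $h$ is then good at $v$.

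\medskip\noindent{\bf Step 3: local conditions.}
We show that each of the following conditions holds on a non-empty open subset of $K_v^{14}$, on which $\omega$ is invertible and \eqref{eqn:match} has a one-dimensional space of solutions.

(a) {\em For any $v\notin\Sigma$: $h$ is prime to $\Delta$ modulo $v$.} Apply Lemma~\ref{lem:local} to $t$ and $t'$. We obtain points $R$, $R'$, elements $\zeta_v$, $\zeta_v'$, and two Lagrangians of the same family with generic reductions. For these, the product of the ten polynomials $\omega_i^\pm\Phi_i^\pm$ is non-zero modulo $v$ and has degree $50$. So it takes a unit value at some integral $\omega\in V\otimes K_v$. This gives a solution of $j\xi=z\,j\xi'$ with $z=(\zeta_v/\zeta_v')(\omega/\overline\omega)$ and with $\zeta_v^{-1}j(\xi)$ a unit. As $N(z)=N(z_0)$, Hilbert's Theorem 90 puts this equation in the form \eqref{eqn:match}.

For the other conditions, let $Z$ be the variety of Lemma~\ref{lem:Z} for $P$ and $P'$. By that lemma and Hilbert's Theorem 90, every smooth $K_v$-point of $Z$ is a limit of points given by \eqref{eqn:match}.

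(b) {\em For finite $v\in\Sigma$: both $(R,\xi)$ and $(R',\xi')$ lie in $\mathcal{U}_v$.} Take the vectors given by (2) for $P$ and $P'$, and scale the second by $\sqrt{\nu'/\nu}\in K_v$. We obtain a point of $Z(K_v)$. It is smooth, since $h_P$ is a submersion there.

(c) {\em For two suitable places $v_1$, $v_2\notin\Sigma$: $h$ is prime to $\Delta$ modulo both, is irreducible of degree $3$ modulo $v_1$, and has irreducible factors of degrees $2$ and $1$ modulo $v_2$.} Let $K_X$ be the field of definition of all the lines of $X$. Take $v_1$, $v_2$ large and completely split in $K_X$. The generic fibre of $Z$ is geometrically irreducible, so Lang-Weil and Hensel's Lemma give the required smooth points of $Z$.

\medskip\noindent{\bf Step 4: conclusion.}
Apply strong approximation with a large set $\Sigma'\supseteq\Sigma\cup\{v_1,v_2\}$. Impose (b) at the finite places of $\Sigma$, (c) at $v_1$ and $v_2$, and (a) at the other finite places of $\Sigma'$. We obtain points $(R,\xi)$, $(R',\xi')\in\cI^0(K)$ above $t$, $t'$, with a common cubic $h$ that is good at every $v\notin\Sigma$. By (c), the Galois group of $h$ over $K_X$ is the full symmetric group. So the splitting field of $h$ meets $K_X$ in $K$, and $X$ has no line over it. Thus Section~\ref{sec:group} applies to $h$.

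By Step 1, $L_\xi$ and $L_{\xi'}$ are linked at the finite places of $\Sigma$. Proposition~\ref{prop:orbit} and Lemma~\ref{lem:inv} show that $\sigma(L_\xi)$ and $\sigma(L_{\xi'})$ are equivalent. By Lemma~\ref{lem:sigma}, both $P$ and $\sigma(L_\xi)$ are joined to $o$ by $K$-edges with label $t$, so they are equivalent. The same holds for $P'$ and $\sigma(L_{\xi'})$. Hence $P$ and $P'$ are equivalent. \qed

\section{Proofs of Theorems~\ref{thm:mw} and~\ref{thm:finite}}\label{sec:proofs}

We return to an arbitrary smooth cubic surface $S/K$ with a $K$-line $\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $A_0$ be the intersection of all large sets. Write $P\approx P'$ if $P$ and $P'$ belong to the same large sets. We must show that $\approx$ has finitely many classes. Note that $P\approx R\circ P$ whenever $R\in A_0$ and the line $RP$ meets $S$ in three distinct points. Note also that for any point $P$, over any extension of $K$, the map $R\mapsto R\circ P$ is birational.

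Suppose first that $S$ has a $K$-line skew to $\ell$. As in \cite{Si}, every $K$-point in some dense open set lies on a secant joining $K$-points of the two lines, and so belongs to $A_0$. For any $P\in S(K)$ and general $R\in A_0$ we get $P\approx R\circ P\in A_0$. Thus $A_0=S(K)$.

Otherwise, contracting $\ell$ gives a surface $X$ with no $K$-line. By Lemma~\ref{lem:sat}(i), $A_0$ contains the $K$-points of every smooth fibre through a point of $\ell(K)$. So it is Zariski dense, and contains a general point $o$ of $X$. By Lemma~\ref{lem:sat}(ii), the image of every large set is a saturated set containing $o$. Take $X^0$ and $\Sigma$ from Proposition~\ref{prop:main}. Shrinking $X^0$, we regard it as an open subset of $S\setminus\ell$.

Let $(P_v)\in\prod_{v\in\Sigma}S(K_v)$. Choose $R\in A_0$ such that each line $RP_v$ meets $S$ in three distinct points, with $R\circ P_v\in X^0$. By Proposition~\ref{prop:main} applied to $(R\circ P_v)$, some neighbourhood of $(P_v)$ meets only finitely many classes of $\approx$. The product is compact, so there are finitely many classes in all.

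Finally, let $\spn(B)$ be Zariski dense. The tangent plane at a sufficiently general point of it meets each $K$-line of $S$ in a point of $\spn(B)$ that lies on no other line. The span of such a point contains all $K$-points of the line \cite[Lemma 3.1]{Si}. So $\spn(B)$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mw}]
Start with the finite set $B$ of Lemma~\ref{lem:start}. As long as $\Sec(B)\ne S(K)$, add a missing point to $B$. This produces a strictly increasing sequence of large sets, which stops by Theorem~\ref{thm:finite}.
\end{proof}

\end{document}
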